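\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}

\title{Rectifiable subsets and conformal dimension\\ of planar Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a planar Brownian motion. We prove that almost surely there is a $C^1$ arc, depending on $B$, which meets the range $B[0,1]$ in a set of positive length. This answers a question recorded by M\"orters and Peres (2010).

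We also prove that almost surely every quasisymmetric image of the range, and of the graph of $B$, has Hausdorff dimension at least $2$. Hence both sets have conformal dimension $2$.

Both proofs use thick points and worst-case estimates, as Gwynne and Pfeffer (2019) did for the Liouville quantum gravity metric, with the square root of the Brownian occupation density in place of the Gaussian free field. No knowledge of Liouville quantum gravity is needed.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

The range of a planar Brownian motion $B$ has Hausdorff dimension $2$, yet it almost surely misses any given point other than its starting point. By Fubini's theorem, it meets a rectifiable curve chosen independently from $B$ in a set of zero length. This paper treats two questions in which a geometric object is chosen \emph{after} seeing the path, so that no independence is available.

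The first question is about curves. Pemantle~\cite{pemantle} proved that the range contains no line segment. Zhan~\cite{zhan} showed that it contains an SLE$_2$-type arc, which has dimension $5/4$. The smallest possible dimension of an arc in the range is the subject of a problem of Burdzy~\cite{burdzy}. The list of open problems in the book of M\"orters and Peres~\cite{mp} includes this problem, and records that it is also unknown whether a Lipschitz curve can meet the range in a set of positive length. Our first result (Theorem~\ref{thm-curve}) shows that such a curve exists.

The second question is about metrics. The \emph{conformal dimension} of a metric space, which originates in work of Pansu~\cite{pansu}, measures how far its Hausdorff dimension can be lowered by a quasisymmetric change of metric. It is known for few random fractals. Binder, Hakobyan, and Li~\cite{bhl} proved that the dimension $3/2$ of the graph of one-dimensional Brownian motion cannot be lowered. In contrast, the dimension of fractal percolation can be lowered~\cite{rs}, and the Brownian sphere, of Hausdorff dimension $4$, has conformal dimension $2$~\cite{mt}. For planar Brownian motion we know of no earlier improvement on the trivial bounds $1$ and $2$. Our second result (Theorem~\ref{thm-cdim}) shows that the answer is $2$, for both the range and the graph.

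Our approach shares its use of thick points and worst-case estimates with the work of Gwynne and Pfeffer~\cite{gp} on the KPZ formula. They find the dimension of a set in the Liouville quantum gravity metric by splitting it according to the \emph{thickness} of the Gaussian free field (GFF), that is, the growth rate of its local averages. To handle sets which depend on the field, they prove estimates for all dyadic squares at once, and then treat every set by a deterministic worst-case argument.

We work with the square root of the occupation density of $B$. Where this quantity is large, the path is very dense and the quantity fluctuates like a GFF. Each proof builds a subset of the range, scale by scale, while keeping the occupation density large. Our estimates hold for every square or segment which the construction could encounter, so its choices may depend on the path in an arbitrary way.

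We borrow three ideas. Gaining from a random field by replacing segments with well-chosen thin triangles is the mechanism behind the bound of Ding and Goswami~\cite{dg} for Liouville first passage percolation; related constructions appear in~\cite{ls,dw,opw}. Biskup, Ding, and Goswami~\cite{bdg} combined planar duality with the sign symmetry of the GFF to estimate effective resistances, and we do the same for crossing moduli. Finally, isomorphism theorems have been used before to pass between thick points of the GFF and of random walk; see, e.g.,~\cite{jego}.

\subsection{Definitions and background}

A homeomorphism $f$ from $X\subset\mathbb R^d$ onto a metric space $(Y,D)$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[
\frac{D(f(x),f(y))}{D(f(x),f(z))}\le \eta\left(\frac{|x-y|}{|x-z|}\right),\qquad \forall\text{ distinct }x,y,z\in X .
\]
The \emph{conformal dimension} of $X$ is the infimum of the Hausdorff dimensions $\dim_{\mathcal H}Y$ over all such $f$ and $Y$. If $X$ is connected, one can take $\eta(u)=C\max\{u^c,u^{1/c}\}$ for some $c\in(0,1]$ and $C\geq1$; see~\cite[Chapter 11]{heinonen}.

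Let $L_t$ be the occupation measure of $B|_{[0,t]}$ and let $\DD_r(z)$ be the disk of radius $r$ centered at $z$. We need the following theorem of Dembo, Peres, Rosen, and Zeitouni on thick points.

\begin{thm}[\cite{dprz}]\label{thm-dprz}
Almost surely, for every $t>0$,
\[
\lim_{r\to0}\ \sup_{z\in\CC}\frac{L_t(\DD_r(z))}{r^2\log^2 r}=2 .
\]
\end{thm}

In~\cite{dprz} the path is stopped on leaving the unit disk. The version above follows by scaling, since $t$ lies between the exit times of a small disk and a large disk.

\subsection{Main results}

\begin{thm}\label{thm-curve}
Almost surely, there is a $C^1$ arc $\Gamma\subset\CC$ such that $\Gamma\cap B[0,1]$ has positive length. In particular, the range of planar Brownian motion is not purely $1$-unrectifiable.
\end{thm}

\begin{thm}\label{thm-cdim}
Let $X$ be the range $B[0,1]\subset\CC$ or the graph $\{(B_t,t):t\in[0,1]\}\subset\mathbb R^3$. Almost surely, every quasisymmetric image of $X$ has Hausdorff dimension at least $2$. Consequently, the conformal dimension of $X$ is $2$.
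\end{thm}

The exceptional event in Theorem~\ref{thm-cdim} does not depend on the map or on $\eta$. The last assertion follows from the first because $B$ is H\"older continuous with every exponent below $1/2$, so that $\dim_{\mathcal H}X\le2$.

\begin{cor}
Almost surely, every cluster of a planar Brownian loop soup, of any intensity, has conformal dimension $2$.
\end{cor}
\begin{proof}
There are countably many loops, and the law of the first half of a Brownian bridge is absolutely continuous with respect to that of Brownian motion. So each cluster contains a set to which Theorem~\ref{thm-cdim} applies. Restrictions of quasisymmetric maps are quasisymmetric.
\end{proof}

\begin{remark}
Theorem~\ref{thm-curve} does not produce a rectifiable arc \emph{contained} in the range. Our construction abandons a small part of the curve where the occupation density leaves a prescribed window, and we do not know how to bridge the resulting gaps. We do not settle Burdzy's problem.
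\end{remark}

\subsection{Outline and basic notation}

Theorem~\ref{thm-curve} is proved in Section~\ref{sec-curve}. Replacing a segment by a zigzag of slope $\theta$ increases its length by a factor $1+O(\theta^2)$. By choosing the side of each tooth, one can raise the square root of the occupation density along the segment by order $\theta^{1/2}$ on average. With slope $k^{-0.55}$ at stage $k$, the length stays finite, while the available gain over $k$ stages is much larger than the fluctuations, which are about $k^{1/2}$.

Theorem~\ref{thm-cdim} is proved in Section~\ref{sec-cdim}, which is independent of Section~\ref{sec-curve}. In a square where the path is dense, a length-area argument bounds from below the sum of the squared sizes of the images of its subsquares. The danger is that this sum comes from subsquares where the path is about to thin out. We use duality to show that the map cannot gain anything in this way.

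\medskip\noindent
The letters $c,C$ denote positive constants which may change from line to line. They are universal, except in Sections~\ref{sec-worst} and~\ref{sec-frostman}. We write $x_+=\max\{x,0\}$ and identify planar vectors with complex numbers. The decimal exponents below are not optimized.

\section{A curve which meets the range in positive length}\label{sec-curve}

Throughout this section $L=L_1$. For $k\geq1$ we set
\[
\theta_k=k^{-0.55},\qquad K_k=k^{10},\qquad T_k=k^{1.4},\qquad r_1=\frac12,\qquad r_{k+1}=\frac{\sqrt{1+\theta_k^2}}{2K_k}\,r_k .
\]
At stage $k$ these will be the slope, the number of teeth per segment, the target occupation density, and the segment length. Note that $\log(1/r_k)\asymp k\log k$.

\subsection{Estimates for the occupation density}

Define
\[
\psi_r(w)=\frac{2}{\pi r^2}\left(1-\frac{|w|^2}{r^2}\right)_+,\qquad \ell_r(z)=\int\psi_r(w-z)\,L(dw),\qquad v_r=\frac1\pi\log|\cdot|*\psi_r .
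\]
Then $v_r$ is $C^2$, $\frac12\Delta v_r=\psi_r$, and $v_r(w)=\pi^{-1}\log|w|$ for $|w|\geq r$. Moreover,
\begin{equation}\label{eq-grad}
\nabla v_r(w)=\frac{w}{\pi|w|^2}\left(1-\left(1-\frac{|w|^2}{r^2}\right)_+^2\right).
\end{equation}
In particular, $|\nabla v_r(w)|\le C/(|w|\vee r)$ and $|v_r(w)-\pi^{-1}\log(|w|\vee r)|\le C$.

For a bounded Borel vector field $F$, let $M(F)=\int_0^1F(B_t)\cdot dB_t$ and $[F]=\int|F|^2\,dL$. If $u$ is $C^2$ and $u,\nabla u$ are bounded, then It\^o's formula gives
\begin{equation}\label{eq-ito}
\left|\int\tfrac12\Delta u\,dL+M(\nabla u)\right|\le2\|u\|_\infty .
\end{equation}

\begin{lem}\label{lem-mart}
For each $k$, let $E_k\geq k$ and let $\mathcal F_k$ be a deterministic family of at most $e^{E_k}$ vector fields, each bounded by $e^{k^2}$. Almost surely, for all large $k$,
\[
|M(F)|\le4\sqrt{E_k([F]+e^{-k})},\qquad\forall F\in\mathcal F_k .
\]
\end{lem}
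\begin{proof}
The number $[F]+e^{-k}$ lies in one of $O(k^2)$ intervals $[y,2y]$ with $y=2^ie^{-k}$. By the exponential martingale inequality, $\PP[|M(F)|>4\sqrt{E_ky},\ [F]\le2y]\le2e^{-4E_k}$. Take a union bound and apply the Borel--Cantelli lemma.
\end{proof}

\begin{lem}\label{lem-reg}
Almost surely, the following hold for all large $k$.
\begin{enumerate}
\item[(i)] $L(\DD_r(z))\le k^3r^2$ for all $z\in\CC$ and $r\geq r_{k+3}$.
\item[(ii)] $|\sqrt{\ell_r(z)}-\sqrt{\ell_{r'}(z')}|\le k^{0.6}$ whenever $|z-z'|\le2r_{k-1}$ and $r,r'\in[r_{k+3},2r_{k-1}]$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from Theorem~\ref{thm-dprz}. For (ii), take $k$ so large that $B[0,1]\subset\DD_{k/2}(0)$. If $r'\in[r/3,r]$, then $u=v_{r'}-v_r$ satisfies $|u|\le C$, and $|\nabla u|^2\le C\psi_r$ by~\eqref{eq-grad}. Apply Lemma~\ref{lem-mart} to the fields $\nabla u(\cdot-z)$, with $z\in\DD_k(0)$ and $r,r'\in[r_{k+3}/2,1]$ in grids of mesh $r_{k+3}^4$. We may take $E_k=Ck\log k$. By~\eqref{eq-ito},
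\[
|\ell_{r'}(z)-\ell_r(z)|\le C\sqrt{(k\log k)(\ell_r(z)+1)} .
\]
Since $\ell_r(z)$ is locally $Cr^{-3}$-Lipschitz in $(z,r)$, this extends to all $z$ and all $r_{k+3}\le r'\le r\le r_{k-2}$ with $r\le 2r'$. So each such change of radius alters $\sqrt{\ell+1}$ by at most $C\sqrt{k\log k}$.

Now pass from $(z,r)$ to $(z,r_{k-2})$ in $O(\log k)$ such steps, and likewise for $(z',r')$. By (i),
\[
|\ell_{r_{k-2}}(z)-\ell_{r_{k-2}}(z')|\le Ck^3|z-z'|/r_{k-2}\le1 .
\]
The total change is $O(k^{1/2}\log^{3/2}k)$.
\end{proof}

\subsection{Estimates for all segments}

Let $\sigma$ be a segment of length $r_k$, and cut it into $K_k$ equal \emph{bases}. Over each base there are two isosceles \emph{tents}, one on each side of $\sigma$, whose sides have slope $\pm\theta_k$ relative to $\sigma$. Each side has length $r_{k+1}$. These $4K_k$ sides are the \emph{children} of $\sigma$. A choice of one tent over each base gives a \emph{zigzag} of $\sigma$, made of $2K_k$ children.

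Let $\Sigma_k$ consist of the horizontal segments of length $r_k$ with left endpoint in $r_k\mathbb Z^2\cap\DD_k(0)$, together with all children of members of $\Sigma_{k-1}$ (where $\Sigma_0=\emptyset$). This family is deterministic, and $\#\Sigma_k\le e^{Ck\log k}$ for $k\geq2$.

For $\sigma\in\Sigma_k$, let $\Lambda(\sigma)$ be the average of $\ell_{r_{k+1}}$ over $\sigma$. We call $\sigma$ \emph{balanced} if $\Lambda(\sigma)\in[T_k/2,2T_k]$. The average is attained at a point of $\sigma$, and $k^{0.6}=o(\sqrt{T_k})$. So by Lemma~\ref{lem-reg}, for large $k$ and balanced $\sigma\in\Sigma_k$,
\begin{equation}\label{eq-bal}
\ell_r(w)\le3T_k\quad\text{and}\quad cT_kr^2\le L(\DD_r(w))\le CT_kr^2,\qquad\text{if }\operatorname{dist}(w,\sigma)\le r_{k-1},\ r\in[r_{k+3},r_{k-1}].
\end{equation}

The first estimate bounds the fluctuations of $\Lambda$ along every line of descent.

\begin{lem}\label{lem-energy}
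Almost surely, the following holds for all large $k$. Let $k\le k'<2k$, let $\sigma_k\in\Sigma_k$, and let $\sigma_{j+1}$ be a child of $\sigma_j$ for $k\le j\le k'$. If $\sigma_k,\dots,\sigma_{k'}$ are balanced, then
\[
\sum_{j=k}^{k'}\big(\Lambda(\sigma_{j+1})-\Lambda(\sigma_j)\big)^2\le k^{2.45}.
\]
\end{lem}
\begin{proof}
Let $h_j$ be the average of $v_{r_{j+1}}(\cdot-y)$ over $y\in\sigma_j$, and let $u_j=h_{j+1}-h_j$. Then $\Lambda(\sigma_{j+1})-\Lambda(\sigma_j)=\int\frac12\Delta u_j\,dL$ and $\|u_j\|_\infty\le C\log k$.

Fix $z\in\sigma_{k'+1}$ and write $s=|w-z|$. Each $\sigma_j$ lies in $\DD_{2r_j}(z)$. We have $|\nabla h_j|\le Cr_j^{-1}\log k$ everywhere, and $\nabla h_j(w)=(w-z)/(\pi s^2)+O(r_j/s^2)$ for $s\geq4r_j$. Hence
\[
|\nabla u_j(w)|\le C(\log k)\frac{p_j(s)}{s},\qquad\text{where}\quad p_j(s)=\min\left\{\frac{s}{r_{j+1}},1,\frac{r_j}{s}\right\}.
\]
Note that $\sum_jp_j(s)\le C$. So for a unit vector $(c_j)$ and $F=\sum_jc_j\nabla u_j$, the Cauchy--Schwarz inequality gives
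\[
[F]\le C(\log k)^2\sum_jc_j^2\int\frac{p_j(s)}{s^2}\,L(dw).
\]
Split the last integral into dyadic annuli around $z$. By~\eqref{eq-bal}, those with $s\in[r_{j+3},r_{j-1}]$ contribute at most $CT_k\log k$ in total. The others contribute $O(1)$, by Lemma~\ref{lem-reg}(i) for large $s$ and Theorem~\ref{thm-dprz} for small $s$. Thus $[F]\le CT_k\log^3k$.

Apply Lemma~\ref{lem-mart} to these fields $F$, over all lines of descent (balanced or not) and all $(c_j)$ in a $\frac12$-net of the unit sphere. There are at most $e^{Ck\log k}$ of them. The norm of a vector is at most twice its largest inner product with a member of the net. By~\eqref{eq-ito}, the sum in the lemma is therefore at most $CkT_k\log^4k\le k^{2.45}$.
\end{proof}

The second estimate says that every balanced segment can be steered.

\begin{lem}\label{lem-gain}
Almost surely, for all large $k$, every balanced $\sigma\in\Sigma_k$ has a zigzag such that the mean of $\Lambda$ over its $2K_k$ segments is within $C\log k$ of $\Lambda(\sigma)+T_{k+1}-T_k$.
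\end{lem}
\begin{proof}
\textit{Step 1: setup.}
Drop the index $k$ from $K,T,\theta$, and put $t=r_k/K$ and $\rho=r_{k+2}$. Choose coordinates in which $\sigma=[0,Kt]$. Let $I_b$ be the $b$th base and $z_b$ its midpoint. The tents are parametrized by $y_\pm(x)=x\pm ig(x)$, where $g\geq0$ and $|g'|=\theta$. Let $R_b$ be the open rhombus between the two tents over $I_b$. Set
\[
\Lambda_b^\pm=\frac1t\int_{I_b}\ell_\rho(y_\pm(x))\,dx,\qquad \overline\Lambda=\frac1{2K}\sum_b(\Lambda_b^++\Lambda_b^-),\qquad \Delta_b=\frac{\Lambda_b^+-\Lambda_b^-}2 .
\]
For the zigzag given by $\ep\in\{\pm1\}^K$, the mean in the lemma equals $\overline\Lambda+K^{-1}\sum_b\ep_b\Delta_b$.

Let $H_b(w)=\min\{1,t^2|w-z_b|^{-2}\}$ and $H=\sum_bH_b$. At distance $d$ from $\sigma$ we have $H\le C\min\{1,t/d,Kt^2/d^2\}$. For $d\in[t,Kt]$, the $d$-neighborhood of $\sigma$ is covered by $CKt/d$ disks of radius $d$. Summing over dyadic $d$, with~\eqref{eq-bal} and Lemma~\ref{lem-reg}(i), we obtain
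\begin{equation}\label{eq-H}
\int H^2\,dL\le CTKt^2 .
\end{equation}
Below, Lemma~\ref{lem-mart} is applied to the fields associated with all $\sigma\in\Sigma_k$. The assumption that $\sigma$ is balanced enters only in the bounds for $[F]$.

\medskip\noindent\textit{Step 2: the average over all zigzags.}
We have $\overline\Lambda-\Lambda(\sigma)=\int\frac12\Delta u\,dL$, where $u$ is the average over $x\in\sigma$ of
\[
\tfrac12v_\rho(\cdot-y_+(x))+\tfrac12v_\rho(\cdot-y_-(x))-v_{r_{k+1}}(\cdot-x).
\]
This function is bounded by $C\log k$. The average of its gradient over $x\in I_b$ has modulus at most $Ct^{-1}H_b\log k$, since the leading terms cancel at distance more than $3t$ from $z_b$. By~\eqref{eq-H}, $[\nabla u]\le CTK^{-1}\log^2k$. Lemma~\ref{lem-mart} with $E_k=Ck\log k$ and~\eqref{eq-ito} now give
\begin{equation}\label{eq-mean}
|\overline\Lambda-\Lambda(\sigma)|\le C\log k .
\end{equation}

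\medskip\noindent\textit{Step 3: isolating the main part of $\Delta_b$.}
We have $\Delta_b=\int\frac12\Delta u_b\,dL$ for
\[
u_b=\frac1{2t}\int_{I_b}\big(v_\rho(\cdot-y_+(x))-v_\rho(\cdot-y_-(x))\big)\,dx ,
\]
and $\|u_b\|_\infty\le C\log k$. The complex conjugate of $\nabla u_b$ is the convolution of $\psi_\rho$ with
\[
\frac1{2\pi t}\int_{I_b}\left(\frac1{w-y_+}-\frac1{w-y_-}\right)dx
=\frac it\one_{R_b}(w)-\frac i{2\pi t}\int_{I_b}g'(x)\left(\frac1{w-y_+}+\frac1{w-y_-}\right)dx .
\]
Here we substituted $dx=dy_\pm\mp ig'\,dx$ and applied Cauchy's formula on $\partial R_b$. Since $|g'|=\theta$ and $\int_{I_b}g'=0$, the field $F_b=\nabla u_b+it^{-1}\one_{R_b}$ satisfies
\[
|F_b|\le C\theta t^{-1}H_b\log k+t^{-1}\one\{\operatorname{dist}(\cdot,\partial R_b)\le\rho\}.
\]
The sets in the last term have bounded overlap, and each has $L$-measure at most $CTt\rho$ by~\eqref{eq-bal}. As $\rho/t\le\theta^2$, we deduce from~\eqref{eq-H} that $[\sum_b\ep_bF_b]\le CTK\theta^2\log^2k$ for every $\ep\in\{\pm1\}^K$. Apply Lemma~\ref{lem-mart} with $E_k=K$ to all these fields, and then take $\ep_b$ to be the sign of $M(F_b)$. This gives
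\[
K^{-1}\sum_b|M(F_b)|\le C\theta\sqrt T\log k .
\]
With $N_b=\int_0^1\one_{R_b}(B_s)\,d(\operatorname{Im}B_s)$, it follows from~\eqref{eq-ito} that
\begin{equation}\label{eq-main}
\frac1K\sum_b|\Delta_b|\geq\frac1{Kt}\sum_b|N_b|-C\theta\sqrt T\log k-C\log k .
\end{equation}

\medskip\noindent\textit{Step 4: choosing the signs.}
The rhombi are disjoint, so the martingales which define the $N_b$ are orthogonal. By Knight's theorem~\cite[Section V.1]{ry}, $N_b=W_b(L(R_b))$ for independent linear Brownian motions $W_b$ on an enlarged probability space.

Each $R_b$ contains $c/\theta$ disjoint disks of radius $c\theta t$ and is covered by $C/\theta$ disks of radius $\theta t$. So for balanced $\sigma$, \eqref{eq-bal} gives $L(R_b)\in[cV,CV]$, where $V=T\theta t^2$. The events $\{\inf_{[cV,CV]}|W_b|\geq\sqrt V\}$ are independent and have the same universal positive probability. Except with probability $e^{-cK}$, at least $cK$ of them occur. Since $\sum_k\#\Sigma_k\,e^{-cK_k}<\infty$, almost surely $\sum_b|N_b|\geq cK\sqrt V$ for all large $k$ and all balanced $\sigma\in\Sigma_k$.

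We have $\sqrt{T\theta}=k^{0.425}$ and $\theta\sqrt T=k^{0.15}$, so~\eqref{eq-main} yields
\[
K^{-1}\sum_b|\Delta_b|\geq ck^{0.425}\geq T_{k+1}-T_k .
\]
By~\eqref{eq-bal}, $|\Delta_b|\le3T$, so flipping one sign changes $K^{-1}\sum_b\ep_b\Delta_b$ by less than $1$. Pass from the minimizing signs to the maximizing signs one flip at a time. At some point this quantity is within $1$ of $T_{k+1}-T_k$. We conclude by~\eqref{eq-mean}.
\end{proof}

\subsection{Construction of the curve}

\begin{proof}[Proof of Theorem~\ref{thm-curve}]
\textit{Step 1: setup.}
Fix a path for which Theorem~\ref{thm-dprz} and Lemmas~\ref{lem-reg}--\ref{lem-gain} hold, and let $k_0$ be large. From now on, no further randomness of $B$ is used.

By Theorem~\ref{thm-dprz} and Lemma~\ref{lem-reg}(ii), some horizontal grid segment in $\Sigma_{k_0}$ has $\Lambda\geq T_{k_0}$. Slide it along the grid until it is far from the path, where $\Lambda=0$. Each move changes $\sqrt\Lambda$ by at most $k_0^{0.6}$. We therefore find a segment in $\Sigma_{k_0}$ with $|\Lambda-T_{k_0}|\le3k_0^{1.3}$. Let $\gamma_{k_0}:[0,1]\to\CC$ be its linear parametrization.

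Given the polygon $\gamma_k$, made of segments in $\Sigma_k$, we replace each balanced segment by the zigzag of Lemma~\ref{lem-gain}, and each other segment by an arbitrary zigzag. Call the result $\gamma_{k+1}$, parametrized at constant speed.

Let $x$ be uniform in $[0,1]$, and write $\mathrm P,\mathrm E$ for probability and expectation over $x$. Let $\mathcal G_k$ be generated by the parameter intervals of the segments of $\gamma_k$. Then $\gamma_k'(x)$ is a $(\mathcal G_k)$-martingale, and
\[
|\gamma_k'|=r_{k_0}\prod_{j=k_0}^{k-1}(1+\theta_j^2)^{1/2}.
\]
This converges because $\sum\theta_j^2<\infty$. Hence $\gamma_k$ converges uniformly to a Lipschitz curve $\gamma$, and $|\gamma'|$ is a.e.\ equal to a positive constant.

\medskip\noindent\textit{Step 2: most points stay balanced.}
Let $\sigma_k(x)$ be the segment of $\gamma_k$ with parameter $x$, let $X_k=\Lambda(\sigma_k(x))$, and let $\tau$ be the first $k$ for which $\sigma_k(x)$ is not balanced. By Lemma~\ref{lem-gain}, on $\{k<\tau\}$,
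\[
\mathrm E[X_{k+1}-X_k\mid\mathcal G_k]=T_{k+1}-T_k+O(\log k).
\]
Let $\xi_k=(X_{k+1}-\mathrm E[X_{k+1}\mid\mathcal G_k])\one_{k<\tau}$. These are martingale differences, and Lemma~\ref{lem-energy} gives
\[
\sum_{j=k}^{2k-1}\mathrm E[\xi_j^2]\le\mathrm E\left[\sum_{j=k}^{2k-1}(X_{j+1}-X_j)^2\one_{j<\tau}\right]\le k^{2.45}.
\]
By Kolmogorov's maximal inequality,
\[
\mathrm P\left[\max_{k\le k'<2k}\Big|\sum_{j=k}^{k'}\xi_j\Big|>k^{1.3}\right]\le k^{-0.15}.
\]
Summing over $k=2^ik_0$, $i\geq0$, we see that with $\mathrm P$-probability at least $1/2$ none of these events occurs. In that case $|X_k-T_k|\le Ck^{1.3}<T_k/2$ for every finite $k\in[k_0,\tau]$, which forces $\tau=\infty$.

\medskip\noindent\textit{Step 3: conclusion.}
If $\tau=\infty$, then $\Lambda(\sigma_k(x))>0$ for all $k$, so $\sigma_k(x)$ comes within $r_{k+1}$ of $B[0,1]$. As the range is closed, $\gamma(x)\in B[0,1]$. Thus $E=\gamma^{-1}(B[0,1])$ has measure at least $1/2$.

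A Lipschitz function agrees, together with its derivative, with a $C^1$ function outside a set of arbitrarily small measure~\cite[3.1.16]{federer}. So there are a $C^1$ curve $\widetilde\gamma$ and a set $E'\subset E$ of positive measure on which $\widetilde\gamma=\gamma$ and $\widetilde\gamma'\neq0$. Near a density point of $E'$ which belongs to $E'$, the curve $\widetilde\gamma$ is a regular embedded arc, and it meets $B[0,1]$ in positive length.
\end{proof}

\section{Lower bound for the conformal dimension}\label{sec-cdim}

Let $\mathcal D_n$ be the set of dyadic squares of side $2^{-n}$ in $[0,1]^2$. We first work down to a large finite depth $N$, with parameters
\[
A=N^{0.9},\qquad m=\lfloor N^{0.7}\rfloor,\qquad\kappa=N^{-0.75},\qquad\mathcal S=\{s\in N^{-1}\mathbb Z:|s|\le N^{0.15}\}.
\]
Let $j$ be the integer with $2^j\in[N,2N)$. Let $n_0$ be the integer in $[N^{0.95},N^{0.95}+m)$ such that $m$ divides $N-n_0$.

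\subsection{Crossing moduli weighted by the GFF}

A \emph{block} of $Q\in\mathcal D_n$ is the set $\mathcal T$ of all squares of $\mathcal D_{n+m}$ contained in one given square of $\mathcal D_{n+j+2}$ inside $Q$. A \emph{crossing} of $\mathcal T$ is a sequence of distinct squares of $\mathcal T$ which joins two opposite sides of the block, with consecutive squares sharing at least a corner. A function $\rho:\mathcal T\to[0,\infty)$ is \emph{admissible} if its sum along every crossing is at least $1$. For $w:\mathcal T\to(0,\infty)$, let
\[
\Mod_{\mathcal T}(w)=\inf\Big\{\sum_{q\in\mathcal T}w(q)\rho(q)^2:\rho\text{ admissible}\Big\}.
\]
The following is a weighted form of the classical duality for discrete extremal length; compare~\cite{schramm}.

\begin{lem}\label{lem-dual}
$\Mod_{\mathcal T}(w)\Mod_{\mathcal T}(1/w)\geq1$.
\end{lem}
\begin{proof}
Let $\rho,\rho'$ be admissible. Let $e(q)$ be the least $\rho$-sum of a path of side-adjacent squares from the left column to $q$, both ends included. For $y\in(0,1]$, put $\mathcal C_y=\{q:e(q)-\rho(q)<y\le e(q)\}$. On any side-adjacent path from left to right, the first square with $e(q)\geq y$ lies in $\mathcal C_y$. By planarity, $\mathcal C_y$ therefore contains a crossing from top to bottom. Hence
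\[
1\le\int_0^1\sum_{q\in\mathcal C_y}\rho'(q)\,dy\le\sum_q\rho(q)\rho'(q)\le\Big(\sum_qw\rho^2\Big)^{1/2}\Big(\sum_q\rho'^2/w\Big)^{1/2}.\qedhere
\]
\end{proof}

Let $U=(-1,2)^2$ and let $G=(-\frac12\Delta)^{-1}$ be its Dirichlet Green's function. On $[0,1]^2$ we have $G(x,y)=\pi^{-1}\log|x-y|^{-1}+O(1)$. Let $\phi$ be the GFF with covariance $G$. For a square $q$, let $\phi_q$ be the average of $\phi$ over $q$, and let $Y_q$ be the average of the Wick square ${:}\phi^2{:}$ over $q$.

If $q\in\mathcal D_n$ with $n\le N$, then $\Var\phi_q\le CN$. Also $Y_q-\phi_q^2+\Var\phi_q$ is the average over $q$ of ${:}(\phi-\phi_q)^2{:}$. The covariance of $\phi-\phi_q$ on $q$ is at most $C+C|\log(2^n|x-y|)|$ in absolute value, so this average is an element of the second Wiener chaos with bounded variance. Such variables have exponential tails, whence
\begin{equation}\label{eq-wick}
\PP\big[|Y_q-\phi_q^2|>N^{1.1}\big]\le Ce^{-cN^{1.1}} .
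\end{equation}

\begin{lem}\label{lem-gff}
Let $N$ be large and $Q\in\mathcal D_n$ with $n\le N-m$. With probability at least $1-\exp(-N^{1.02})$, for every $s\in\mathcal S$ there is a block $\mathcal T$ of $Q$ such that
\[
\max_{q\in\mathcal T}|\phi_q-\phi_Q|\le\tfrac12N^{0.71}\qquad\text{and}\qquad\Mod_{\mathcal T}\big(e^{s(\phi_q-\phi_Q)}\big)\geq\exp(-N^{0.67}).
\]
\end{lem}
\begin{proof}
There are at least $N^2$ squares $P\in\mathcal D_{n+j}$ in $Q$. By the Markov property, $\phi=\sum_P\phi^P+\mathfrak h$, where the $\phi^P$ are independent zero-boundary GFFs and $\mathfrak h$ is harmonic inside each $P$. Let $\mathcal T_P$ be the block given by one of the four central squares in the $4\times4$ subdivision of $P$.

For $x$ in that central square, $\mathfrak h(x)$ is the average of $\phi-\phi^P$ over the disk centered at $x$ of radius $2^{-n-j}/8$. So $\Var(\mathfrak h(x)-\phi_Q)\le C\log N$. The same bound holds for the average $\mathfrak h_q$ over any $q\in\mathcal T_P$. Thus, except with probability $2\cdot4^m\exp(-cN^{1.04}/\log N)$,
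\begin{equation}\label{eq-harm}
|\mathfrak h_q-\phi_Q|\le N^{0.52},\qquad\forall P,\ \forall q\in\mathcal T_P .
\end{equation}

Fix $s$. Since $\phi^P$ and $-\phi^P$ have the same law, Lemma~\ref{lem-dual} shows that $\Mod_{\mathcal T_P}(e^{s\phi^P_q})\geq1$ with probability at least $1/2$. Since $\Var\phi_q^P\le Cm$, we have $\max_{q\in\mathcal T_P}|\phi^P_q|\le\frac14N^{0.71}$ with probability at least $3/4$. By independence, some $P$ has both properties, except with probability $(3/4)^{N^2}$. By~\eqref{eq-harm}, its block satisfies the conclusion. Finally, take a union bound over $s\in\mathcal S$.
\end{proof}

\subsection{Transfer to Brownian motion}

Given a path of finite duration and a dyadic square $q$, define its \emph{level}
\[
a_q=\left(\frac{2\times(\text{time spent in }q)}{\operatorname{area}(q)}\right)^{1/2}.
\]

\begin{defn}\label{def-good}
A square $Q\in\mathcal D_n$ is \emph{good} if either $a_Q<A/2$, or for every $s\in\mathcal S$ there is a block $\mathcal T$ of $Q$ with
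\[
\max_{q\in\mathcal T}|a_q-a_Q|\le N^{0.71}\qquad\text{and}\qquad\Mod_{\mathcal T}\big(e^{s(a_q-a_Q)}\big)\geq\exp(-N^{0.68}).
\]
The path is \emph{$N$-good} if every $Q\in\mathcal D_n$ with $n\le N-m$ is good and some $Q_0\in\mathcal D_{n_0}$ has $a_{Q_0}\geq A$. A path $\omega:[0,1]\to\CC$ started at $0$ is \emph{$N$-rich} if $x+\omega|_{[0,t]}$ is $N$-good for a set of $(x,t)\in[0,1]^2\times(0,1]$ of positive measure.
\end{defn}

\begin{prop}\label{prop-rich}
The probability that $B|_{[0,1]}$ is $N$-rich tends to $1$ as $N\to\infty$.
\end{prop}
\begin{proof}
\textit{Step 1: Dynkin's isomorphism.}
Let $\chi$ be the indicator of $[0,1]^2$, let $\mathcal Z=\langle\chi,G\chi\rangle$, and let $\tau_U$ be the exit time from $U$. Define a probability measure $\mathbf P$ on finite paths by
\[
\mathbf E[F]=\frac1{\mathcal Z}\int\chi(x)\,\EE_x\left[\int_0^{\tau_U}F(B|_{[0,t]})\chi(B_t)\,dt\right]dx .
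\]
Sample a path from $\mathbf P$, independently from $\phi$. The isomorphism theorem of~\cite{dynkin} says that $(a_q^2+Y_q)_q$ has the law of $(Y_q)_q$ under the weighted measure $\mathcal Z^{-1}\phi_{[0,1]^2}^2\,d\PP$. Here $q$ ranges over $\bigcup_{n\le N}\mathcal D_n$.

We recall the proof. For a bounded $V\geq0$, put $G_V=(-\frac12\Delta+V)^{-1}$. By the Feynman--Kac formula, the exponential of minus the integral of $V$ along the path has $\mathbf P$-mean $\mathcal Z^{-1}\langle\chi,G_V\chi\rangle$. Weighting $\PP$ by $\exp(-\frac12\int V{:}\phi^2{:})$ and normalizing turns $\phi$ into a centered Gaussian field with covariance $G_V$. Hence
\[
\mathcal Z^{-1}\EE\Big[\phi_{[0,1]^2}^2e^{-\frac12\int V:\phi^2:}\Big]=\mathcal Z^{-1}\langle\chi,G_V\chi\rangle\,\EE\Big[e^{-\frac12\int V:\phi^2:}\Big].
\]
Taking $V$ to be a nonnegative combination of indicators of squares shows that the two Laplace transforms agree.

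We may therefore couple the path and $\phi$ with a field $\phi'$, having the weighted law, so that
\begin{equation}\label{eq-iso}
a_q^2=Y_q'-Y_q\qquad\text{for all }q .
\end{equation}
By the Cauchy--Schwarz inequality, an event of probability $\ep$ for $\phi$ has probability at most $C\sqrt\ep$ for $\phi'$.

\medskip\noindent\textit{Step 2: all squares are good.}
Fix $Q\in\mathcal D_n$ with $n\le N-m$. Let $\mathcal Q$ consist of $Q$ and its subsquares in $\mathcal D_{n+m}$.

Let $E_Q$ be the event that $|\phi_q|\le N^{0.71}$ and $|Y_q-\phi_q^2|\le N^{1.1}$ for all $q\in\mathcal Q$. We have $\Var\phi_Q\le CN$ and $\Var(\phi_q-\phi_Q)\le Cm$. Together with~\eqref{eq-wick}, this gives $\PP[E_Q]\geq1/2$ for large $N$.

Let $E_Q'$ be the event that $\phi'$ satisfies the conclusion of Lemma~\ref{lem-gff} and $|Y_q'-(\phi_q')^2|\le N^{1.1}$ for all $q\in\mathcal Q$. It fails with probability at most $\exp(-N^{1.01})$.

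We claim that $Q$ is good on $E_Q\cap E_Q'$. On this event, \eqref{eq-iso} gives $|a_q^2-(\phi_q')^2|\le2N^{1.42}$ for all $q\in\mathcal Q$. Suppose $a_Q\geq A/2$, and let $\varsigma$ be the sign of $\phi_Q'$. Given $s\in\mathcal S$, take the block $\mathcal T$ which Lemma~\ref{lem-gff} provides for $\phi'$ and $\varsigma s$. For $q\in\mathcal T\cup\{Q\}$ we have $\varsigma\phi_q'\geq A/3$, and hence $|a_q-\varsigma\phi_q'|\le6N^{0.52}$. Therefore
\[
|a_q-a_Q-\varsigma(\phi_q'-\phi_Q')|\le12N^{0.52},\qquad\forall q\in\mathcal T .
\]
Since $|s|\le N^{0.15}$, both bounds in Definition~\ref{def-good} follow.

Whether $Q$ is good depends only on the path, which is independent from $E_Q$. Thus
\[
\tfrac12\,\mathbf P[Q\text{ is not good}]\le\PP[\{Q\text{ is not good}\}\cap E_Q]\le\exp(-N^{1.01}).
\]
There are fewer than $4^{N}$ squares to consider, so all are good with $\mathbf P$-probability tending to $1$.

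\medskip\noindent\textit{Step 3: conclusion.}
$\mathbf P$-almost every path has an initial piece inside $(0,1)^2$. Apply Theorem~\ref{thm-dprz} to that piece, and note that a disk of radius $2^{-n_0}$ meets at most nine dyadic squares of side $2^{-n_0}$. For all large $N$, some $Q_0\in\mathcal D_{n_0}$ has $a_{Q_0}\geq cn_0\geq A$. So $\mathbf P[\text{the path is not $N$-good}]\to0$.

Let $J$ be the measure of the set of $(x,t)\in[0,1]^2\times(0,1]$ such that $x+B[0,t]\subset U$ and $x+B_t\in[0,1]^2$. By the definition of $\mathbf P$,
\[
\EE\big[J\,\one\{B|_{[0,1]}\text{ is not $N$-rich}\}\big]\le\mathcal Z\,\mathbf P[\text{the path is not $N$-good}]\to0 .
\]
Since $J$ is positive and does not depend on $N$, the proposition follows.
\end{proof}

\subsection{Bound for the worst-case metric}\label{sec-worst}

Write $X=Z[0,1]$, where $Z_t=(B_t,0)$ for the range and $Z_t=(B_t,t)$ for the graph. This subsection is deterministic. Fix a quasisymmetric map $f:X\to(Y,D)$ and $p\in(0,2)$. Constants may now depend on $f$ and $p$.

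For $z\in X$, let
\[
\delta(z,r)=\sup\{D(f(z),f(y)):y\in X,\ |y-z|\le r\}.
\]
Since $X$ is connected, for small $r$ it contains a point at distance exactly $r$ from $z$. Comparing with such points, and using the power form of $\eta$ and the triangle inequality, we get the following for all sufficiently small distances and radii:
\begin{align}
c\,\delta(z,|z-y|)&\le D(f(z),f(y))\le\delta(z,|z-y|),\label{eq-qs1}\\
c\,(r'/r)^C&\le\frac{\delta(z',r')}{\delta(z,r)}\le C(r'/r)^c\qquad\text{if }|z-z'|\le10r,\ r'\le10r .\label{eq-qs2}
\end{align}

\begin{prop}\label{prop-sum}
Let $N$ be large, depending on $f$ and $p$, and let $R\le2^{-N}$. Suppose that $I=[t_0,t_0+R^2]\subset[0,1]$ and that the path $u\mapsto R^{-1}(B_{t_0+R^2u}-B_{t_0})$, $u\in[0,1]$, is $N$-rich. Then there is a finite set $\mathcal P\subset Z(I)$, with mutual distances at least $4R2^{-N}$, such that
\[
\sum_{z\in\mathcal P}\delta(z,R2^{-N})^p\geq e^{cN}\delta(Z_{t_0},R)^p .
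\]
\end{prop}
\begin{proof}
\textit{Step 1: setup.}
Choose a translated initial piece of the rescaled path which is $N$-good. Levels will refer to this piece. For $q\in\mathcal D_n$ with $n\le N$ and $a_q>0$, choose a time at which the piece is in $q$. Let $z_q\in Z(I)$ be the corresponding point of $X$, and put $d(q)=\delta(z_q,R2^{-n})$.

The last coordinates of points of $Z(I)$ differ by at most $R^2\le R2^{-N}$. So $|z_q-z_{q'}|\le4R2^{-n}$ if $q'$ is a neighbor of $q$ in $\mathcal D_n$ or a subsquare of $q$.

We give each square a weight which records both the size of its image and its level:
\[
W(q)=d(q)^p\exp\big(-\kappa(A-a_q)_+^2\big).
\]

\medskip\noindent\textit{Step 2: the weight grows in one step.}
Let $Q\in\mathcal D_n$ with $n\le N-m$ and $a_Q\geq A/2$. Then $2\kappa(A-a_Q)_+\le N^{0.15}$, so we can choose $s\in\mathcal S$ within $1/N$ of this number. Let $\mathcal T(Q)$ be the block which Definition~\ref{def-good} provides for $s$. All of its squares have positive level.

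The points $z_q$ at the two ends of a crossing of $\mathcal T(Q)$ are at distance at least $R2^{-n}/(16N)$. By~\eqref{eq-qs1} and~\eqref{eq-qs2}, their images are at distance at least $N^{-C}d(Q)$. The images of consecutive points $z_q,z_{q'}$ of the crossing are at distance at most $Cd(q)$. By the triangle inequality, $\rho(q)=N^Cd(q)/d(Q)$ is admissible for a suitable $C$. Hence
\[
\sum_{q\in\mathcal T(Q)}d(q)^2e^{s(a_q-a_Q)}\geq N^{-C}\exp(-N^{0.68})\,d(Q)^2 .
\]
By~\eqref{eq-qs2}, $d(q)\le C2^{-cm}d(Q)$. As $p<2$ and $N^{0.68}=o(m)$, it follows that
\begin{equation}\label{eq-psum}
\sum_{q\in\mathcal T(Q)}d(q)^pe^{s(a_q-a_Q)}\geq e^{cm}d(Q)^p .
\end{equation}
Now use the inequality $(x-y)_+^2\le x_+^2-2x_+y+y^2$ with $x=A-a_Q$ and $y=a_q-a_Q$. Since $|y|\le N^{0.71}$,
\[
-\kappa(A-a_q)_+^2\geq-\kappa(A-a_Q)_+^2+s(a_q-a_Q)-1-N^{0.67}.
\]
Combining this with~\eqref{eq-psum}, we find $c_1>0$ such that
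\begin{equation}\label{eq-step}
\sum_{q\in\mathcal T(Q)}W(q)\geq e^{2c_1m}W(Q).
\end{equation}

\medskip\noindent\textit{Step 3: iteration.}
Take $Q_0\in\mathcal D_{n_0}$ with $a_{Q_0}\geq A$, so that $W(Q_0)=d(Q_0)^p$. Let $\mathcal A_0=\{Q_0\}$. Let $\mathcal A_{i+1}$ consist of the squares of level at least $A/2$ in the blocks $\mathcal T(Q)$ for $Q\in\mathcal A_i$.

A square $q$ discarded at this stage has level below $A/2$ and $d(q)\le Cd(Q_0)$. Since $\kappa A^2=N^{1.05}$, the total weight discarded at one stage is at most
\[
C4^N\exp(-N^{1.05}/4)\,W(Q_0)\le W(Q_0).
\]
By~\eqref{eq-step} and induction, the total weight of $\mathcal A_i$ is at least $e^{c_1mi}W(Q_0)$. For $i=(N-n_0)/m$ we have $\mathcal A_i\subset\mathcal D_N$ and
\[
\sum_{q\in\mathcal A_i}d(q)^p\geq e^{c_1(N-n_0)}d(Q_0)^p .
\]
By~\eqref{eq-qs2}, $d(Q_0)\geq c2^{-Cn_0}\delta(Z_{t_0},R)$, and $n_0=o(N)$. Finally, divide $\mathcal D_N$ into $25$ classes according to position modulo $5$, and keep the class which contributes most to the sum. The points $z_q$ for the squares of $\mathcal A_i$ in that class form the required set $\mathcal P$.
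\end{proof}

\subsection{Proof of the dimension bound}\label{sec-frostman}

\begin{proof}[Proof of Theorem~\ref{thm-cdim}]
\textit{Step 1: rich intervals are everywhere.}
For $n\geq1$, put $N=\lfloor\sqrt n\rfloor$ and $R=2^{-n}n^{-2}$. Cut $[0,1]$ into $4^nn^2$ equal windows, and cut each window into $n^2$ intervals of length $R^2$. The rescaled paths on these intervals are independent Brownian motions. For large $n$, each is $N$-rich with probability at least $1/2$, by Proposition~\ref{prop-rich}.

By the Borel--Cantelli lemma, almost surely for all large $n$, every window contains an $N$-rich interval. By L\'evy's modulus of continuity, almost surely for all large $n$, the image of every window under $Z$ has diameter at most $2^{-n}/10$. Fix a path with these two properties. They do not refer to any map, so we may now let $f$ and $p<2$ be arbitrary.

\medskip\noindent\textit{Step 2: a Cantor set.}
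Let $n$ be large and let $n'=n+N+\lceil2\log_2n\rceil$, so that $2^{-n'}\le R2^{-N}\le2\cdot2^{-n'}$. Given $z=Z_t\in X$, apply Proposition~\ref{prop-sum} to a rich interval in the window containing $t$. By~\eqref{eq-qs2}, $\delta(Z_{t_0},R)\geq n^{-C}\delta(z,2^{-n})$, and $e^{cN}$ exceeds any power of $n$. We obtain finitely many \emph{successors} $z'\in X$ of $z$, within $2^{-n}/10$ of $z$ and at mutual distances at least $4\cdot2^{-n'}$, such that
\begin{equation}\label{eq-succ}
\sum_{z'}\delta(z',2^{-n'})^p\geq\delta(z,2^{-n})^p .
\end{equation}

Start from one point and a large $n_1$, and iterate with $n_{i+1}=n_i'$. The closed balls in $X$ of radius $2^{-n_i}$ around the points of generation $i$ are disjoint, and each lies in the ball of its predecessor. Let $\mathcal K\subset X$ be the limiting compact set.

Define a probability measure $\nu$ on $\mathcal K$ by dividing the mass of each ball among its successors in proportion to the terms of~\eqref{eq-succ}. The generation-$i$ ball centered at $z$ then has mass at most $C\delta(z,2^{-n_i})^p$. Since $\delta(z,2^{-n})\le C2^{-cn}$, the measure $\nu$ has no atoms.

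\medskip\noindent\textit{Step 3: the mass distribution principle.}
Let $E\subset\mathcal K$ be a Borel set with at least two points. Let $i$ be the last generation in which a single ball contains $E$, and let $z$ be its center. Then $E$ contains two points at distance at least $2^{-n_{i+1}}$. By~\eqref{eq-qs1} and~\eqref{eq-qs2}, for each $\ep>0$,
\[
\diam f(E)\geq c\,2^{-C\sqrt{n_i}}\,\delta(z,2^{-n_i})\geq c_\ep\,\delta(z,2^{-n_i})^{1+\ep},
\]
where the second inequality uses $\delta(z,2^{-n_i})\le C2^{-cn_i}$. Hence $\nu(E)\le C_\ep(\diam f(E))^{p/(1+\ep)}$. By the mass distribution principle, $\dim_{\mathcal H}f(X)\geq p/(1+\ep)$. Now let $\ep\to0$ and $p\to2$.
\end{proof}

\end{document}
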